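\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{amsthm}
\usepackage{enumitem}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\erew}{\textsf{EREW}}
\newcommand{\crcw}{\textsf{CRCW}}
\newcommand{\pram}{\textsf{PRAM}}
\newcommand{\addr}{\mathrm{addr}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\out}{\mathrm{out}}

\title{Deterministic Shared Memory with Logarithmic Slowdown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of implementing shared memory deterministically on a network of bounded degree. For $n$ processors and a memory of polynomial size, randomized simulations with slowdown $O(\log n)$ have been known since the 1980s. The best known deterministic slowdown is $O(\log^2 n/\log\log n)$ [Herley, Bilardi, SICOMP 1994], which is optimal among on-line schemes that update each copy of a cell by a separate message.

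Our main result closes this gap for programs with exclusive memory access. We construct a bounded-degree network on $n$ nodes that deterministically simulates any $T$ steps of an $n$-processor \erew{} \pram{} in $O(T\log n+\log^2 n)$ time. Thus, every such program that runs for at least $\log n$ steps is slowed down by only $O(\log n)$.

As a second application of our memory scheme, we show that the same network simulates each step of a \crcw{} \pram{} with $n\log n$ processors in $O(\log^2 n)$ worst-case time, which is again a logarithmic overhead in work.
\end{abstract}

\tableofcontents

\section{Introduction}
Parallel algorithms are most easily written for a shared memory, while a large parallel machine consists of nodes that have their own memories and only a few neighbors. The cost of bridging this difference is one of the oldest questions in parallel computing \cite{VB81,MV84,UW87,Val90}. In its standard form, the task is to simulate a \pram{} with $n$ processors and $m$ shared cells on a bounded-degree network of $n$ nodes (see Section~\ref{sec:prelim} for formal definitions). The \emph{slowdown} of a simulation is the ratio between the running times of the network and the \pram{}. In this discussion, $m$ is polynomial in $n$.

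With randomness, the problem is well understood. Karlin and Upfal \cite{KU88} and Ranade \cite{Ran91} spread the cells over the nodes by a random hash function, and obtain a slowdown of $O(\log n)$ with high probability. This is within a constant factor of the diameter of the network. Their guarantee requires the requests to be independent of the hash function, since for any fixed placement of a large memory there is a step in which all processors address the same node. This leads to the following question.

\begin{center}
\emph{Can a bounded-degree network simulate a \pram{} deterministically with slowdown $O(\log n)$?}
\end{center}

We answer it in the affirmative for the exclusive-read exclusive-write (\erew) \pram{}. The best bound in the literature, also for this model, is $O(\log^2 n/\log\log n)$ \cite{HB94}.

\paragraph{Some background on deterministic simulations.}
To avoid a hot node, a deterministic scheme keeps several copies of each cell \cite{MV84}. Upfal and Wigderson \cite{UW87} showed that it suffices for every read and every write to reach a \emph{majority} of the copies, provided that copies carry timestamps. With $\Theta(\log m)$ well-placed copies per cell, any $n$ requests can reach their majorities without overloading a node. Alt, Hagerup, Mehlhorn and Preparata \cite{AHMP87} obtained a slowdown of $O(\log^2 n)$ on a bounded-degree network in this way, and Herley and Bilardi \cite{HB94} improved it to $O(\log n\log m/\log\log n)$.

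In these bounds, one logarithm counts the copies and the other is the distance to each of them. The product is unavoidable for on-line schemes with \emph{point-to-point} communication, in which each copy is updated by a message of its own. For $m\geq n^{1+\epsilon}$, such schemes have slowdown $\Omega(\log^2 n/\log\log n)$ \cite{AHMP87,KU88,HB94}. With a budget of $O(\log n)$ time, a request can afford only a constant number of hops for each of its $\Theta(\log n)$ copies.

\subsection{Our Contribution}
Our main result is the following (see Section~\ref{sec:main}). The time bound counts local computation as well as communication.

\begin{restatable}[Simulating an \erew{} program]{theorem}{ThmMain}
\label{thm:main}
Fix $\gamma>0$. For all $m\geq n$, there is a bounded-degree network on $n$ nodes that deterministically simulates any $T$ steps of an $(n,m)$-\erew{} \pram{} in time $O((T+\log n)\log m)$. Each node uses $O((m/n)\log m+nm^{\gamma})$ words of memory.
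\end{restatable}

For polynomial $m$ and $T\geq\log n$, the slowdown is $O(\log n)$. This matches the randomized bound. It also matches the $\Omega(\log n)$ lower bound of Meyer auf der Heide, Storch and Wanka \cite{MSW97}, which holds in their general model of network simulations even when the simulated machine is itself a bounded-degree network. For $m\geq n^{2+\epsilon}$ and a suitable $\gamma$, the total memory is $O(m\log m)$ words, including the description of where the copies reside.

The theorem rests on a new memory scheme, given in Section~\ref{sec:walks}. It serves almost all requests of a list in logarithmic time, and it does so for every prefix of the list at once.

\begin{restatable}[Prioritized and complete access]{theorem}{ThmAccess}
\label{thm:access}
Fix $\gamma>0$. For all $m\geq n$, a bounded-degree network on $n$ nodes, with $O((m/n)\log m+nm^{\gamma})$ words per node, can maintain $m$ cells under the following deterministic operations.
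\begin{enumerate}[label=(\alph*)]
\item Given an ordered list of at most $3n$ distinct addresses, with $O(1)$ per node, it reads some of them in time $O(\log m)$. For every $R$, at most $R/32$ of the first $R$ addresses remain unread.
\item Given $O(\log n)$ addresses per node, all distinct, it reads all of them, or writes given values to all of them, in time $O(\log n\log m)$.
\end{enumerate}
\end{restatable}

If the \pram{} has a logarithmic factor more processors than the network, then part (b) alone gives a logarithmic overhead in work. This holds even with concurrent access, and for each step separately (see Section~\ref{sec:crcw}).

\begin{restatable}[Simulating a \crcw{} step with slackness]{theorem}{ThmSlack}
\label{thm:slack}
The network of Theorem~\ref{thm:access} deterministically simulates each step of an $(n\lceil\log n\rceil,m)$-\crcw{} \pram{}, on-line, in worst-case time $O(\log n\log m)$.
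\end{restatable}

\noindent\textbf{A remark on non-uniformity.}
Like the schemes of \cite{UW87,AHMP87,HB94}, ours uses a table whose existence is proven by a probabilistic argument. The table depends only on $n$ and $m$. With probability at least $1/2$, a random table works for all programs and all inputs simultaneously, including those that are chosen with knowledge of the table. Our constants, and in particular the degree of the network, are large.

\medskip\noindent\textbf{What remains open.}
Theorem~\ref{thm:main} executes the program speculatively and commits its results once every $\lceil\log n\rceil$ steps. Its bound holds for every execution, but it is not a bound on the latency of a single step, and its proof uses exclusive access. We do not obtain slowdown $O(\log n)$ for an $n$-processor \crcw{} \pram{}, or for a simulation that must finish each step of $n$ processors before starting the next.

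\subsection{Technical Overview}
We identify the network with a group $\Gamma$ of order $\Theta(n)$ whose Cayley graph is an expander. The copies of a cell $x$ are placed along a walk $\pi_0(x),\pi_1(x),\dots$ of length $O(\log m)$, in which each step multiplies \emph{on the left} by a few random generators. A single packet that follows this walk meets all copies of $x$, at a constant cost per copy.

The difficulty is congestion. Since the addresses are chosen after the walks are fixed, many of the walks may be made to pass through a small region. A packet does not need the copies in that region, but it needs those that lie beyond it. Waiting in line can take too long, and dropping the packet loses the rest of its walk.

We bypass such regions by multiplying \emph{on the right}. A packet that is in trouble moves sideways, from $\pi_t(x)$ to $\pi_t(x)\delta$, and remembers the string $\delta$. Left and right multiplications commute, so it can keep taking the steps of its walk from there, in parallel to the original track. It later returns by undoing $\delta$ one letter at a time. Every move of a packet contains fresh random generators on one of the two sides, and expansion then makes collisions rare. Each collision creates a constant amount of \emph{debt}, and every indebted packet repays one unit per round. Hence, most packets are on their own walks most of the time. For $R$ packets, this fails with probability much smaller than $m^{-R}$, so one choice of the walks is good for all lists of requests. Collisions are resolved by priority, which gives the guarantee for every prefix.

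This leaves a constant fraction of the requests unserved, and retrying them before the next \pram{} step would cost another logarithmic factor. We therefore proceed without them, using guesses, and repair the past while simulating the present. A wrong guess may cause further wrong guesses. With exclusive access, however, it directly affects at most three later operations: the next one of the same processor, the next one on the cell that it should have accessed, and the next one on the cell that it accessed instead. We give an error of age $j$ the weight $8^j$, and give older requests higher priority. One repair sweep over the recent history then halves the total weight of the errors. In particular, only $O(n)$ guesses change in a sweep, although the history has $n\log n$ entries. This is what allows a sweep to run in logarithmic time.

\subsection{Additional Related Work}
On the complete network, deterministic slowdown $O(\log n)$ is known for polynomial $m$ \cite{AHMP87}. On bounded-degree networks, Herley \cite{Her89} obtained $O(\log n\log\log n)$ for small memories of size $m=n\log^{O(1)}n$. Luccio, Pietracaprina and Pucci \cite{LPP90} obtained $O(\log^2 n/\log\log n)$ on a mesh of trees with $O(n^2)$ switches. The closest predecessor of our memory scheme is that of Herley, Pietracaprina and Pucci \cite{HPP01}, who depart from point-to-point communication by splitting and combining messages. Their results are for meshes and fat-trees, where the slowdown is polynomial in $n$.

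Several ideas that we use come from elsewhere. Majorities with timestamps are taken from \cite{UW87}. Replacing independent samples by a walk on an expander goes back to \cite{AKS87}. Commuting left and right Cayley graphs are the basis of the locally testable codes of \cite{DELLM22}. Our debt is in the spirit of the potential arguments of interactive coding \cite{Sch96}. Executing ahead and rolling back is the principle of Jefferson's Time Warp \cite{Jef85}, and hiding latency by parallel slackness is due to Valiant \cite{Val90}.

\section{Preliminaries}
\label{sec:prelim}
Throughout, $n$ is sufficiently large, $m\geq n$, logarithms are in base 2, and $L=\lceil\log n\rceil$. A \emph{word} has $\Theta(\log m)$ bits, and the usual arithmetic and bitwise operations on words take unit time. Items, messages and records consist of $O(1)$ words.

\subsection{The Model}
\begin{definition}[\textbf{The \pram{} model}]
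\label{def:pram}
An $(n,m)$-\erew{} \pram{} has $n$ synchronous processors, each with a state of $O(1)$ words, and $m$ shared cells of one word each. In a step, a processor in state $s$ reads the value $v$ of the cell $\addr(s)$, replaces it by $\out(s,v)$, and moves to the state $\nxt(s,v)$. These three functions are computable in constant time. In every step of the execution, the $n$ addresses are distinct.

In a \crcw{} \pram{}, a step consists of a read phase and a write phase, and addresses may coincide. Among concurrent writers to a cell, the one with the smallest index succeeds.
\end{definition}

Private arrays of the processors are counted as part of the $m$ cells. An \erew{} program with separate read and write instructions takes the above form after a constant slowdown, where an idle processor accesses a dummy cell of its own. We assume that the three functions are defined on all arguments, by giving illegal operations a default result. Exclusive access is assumed only for the actual execution.

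\begin{definition}[\textbf{Networks and simulations}]
A bounded-degree network is a graph whose maximum degree is a constant independent of $n$ and $m$, and whose nodes are word RAMs. In one time unit, every node performs $O(1)$ operations and exchanges $O(1)$ words with each neighbor. Nodes may store tables that depend only on $n$ and $m$.

In a simulation, the states of the processors are divided evenly among the nodes, and the shared cells are stored in a fixed format. The network receives the initial configuration of the \pram{} in this form, and must produce the final configuration in the same form. A simulation is \emph{on-line} if it completes each step before it sees the requests of the next one.
\end{definition}

\subsection{Sorting, Routing and Lists}
Our network is a union of a constant number of bounded-degree graphs on the same nodes. One of them is a binary tree, on which broadcasts and prefix computations with an associative operation take $O(\log n)$ time. Another is Leighton's network \cite{Lei85}, which is based on \cite{AKS83} and sorts $O(n)$ items, with $O(1)$ per node, in time $O(\log n)$. We often sort items, let them exchange information by prefix computations, and return them to their origins by sorting again.

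The next lemma is a case of the generalized routing theorem of Peleg and Upfal \cite{PU87,PU89}. Since we charge for local computation, we include a proof in Section~\ref{sec:routing}.

\begin{restatable}{lemma}{LemRouting}
\label{lem:routing}
A bounded-degree network on $n$ nodes can deliver any $O(n)$ messages in time $O(\log n)$, provided that each node is the source and the destination of $O(\log n)$ of them.
\end{restatable}

In particular, $O(n)$ items with $O(\log n)$ per node can be \emph{spread} in time $O(\log n)$, so that each node holds $O(1)$ of them. The following consequence is also proven in Section~\ref{sec:routing}.

\begin{restatable}{lemma}{LemList}
\label{lem:list}
The network can maintain an initially empty sorted list of records with distinct keys, with $O(\log n)$ records per node, under $O(\log n)$ batches of updates. A batch consists of $O(n)$ insertions or of $O(n)$ deletions of present records, and each node issues $O(\log n)$ of them. All batches together take time $O(\log^2 n)$. Between batches, a prefix computation along the list takes time $O(\log n)$.
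\end{restatable}

\subsection{Cayley Graphs and Hashing}
For a finite group $\Gamma$ and a set $S\subseteq\Gamma$ that is closed under inverses, define the left and right averaging operators on functions $f:\Gamma\to\mathbb{R}$ by
\[
(P_{\mathrm{left}}f)(g)=\frac{1}{|S|}\sum_{b\in S}f(bg),\qquad (P_{\mathrm{right}}f)(g)=\frac{1}{|S|}\sum_{b\in S}f(gb).
\]

\begin{lemma}
\label{lem:cayley}
There is a constant $\lambda\in(0,1)$ such that for every $N$ there are a group $\Gamma$ with $N\leq|\Gamma|=O(N)$ and a five-element set $S\subseteq\Gamma$, containing the identity and closed under inverses, with the following property. For $P\in\{P_{\mathrm{left}},P_{\mathrm{right}}\}$, every $j\geq 0$, and all $f,f':\Gamma\to\mathbb{R}_{\geq 0}$,
\begin{equation}
\label{eq:mixing}
\left|\langle f,P^jf'\rangle-\frac{\|f\|_1\|f'\|_1}{|\Gamma|}\right|\leq\lambda^j\|f\|_2\|f'\|_2 .
\end{equation}
\end{lemma}
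\begin{proof}
Take $\Gamma=\mathrm{SL}_2(\mathbb{F}_q)$ for the least odd prime $q$ with $q(q^2-1)\geq N$. By Bertrand's postulate, $|\Gamma|=O(N)$. Let $S$ consist of the identity and the matrices
$\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\pm1&1\end{smallmatrix}\right)$.
By Selberg's theorem, the Cayley graphs with respect to these four matrices form a family of expanders (see \cite[Chapter 4]{Lub94}). Thus, the second eigenvalue of $P$ is bounded away from $1$. Since $S$ contains the identity, all eigenvalues are at least $-3/5$. The two operators are symmetric and are conjugate under $g\mapsto g^{-1}$, and so \eqref{eq:mixing} follows for both.
\end{proof}

A \emph{string} is a finite sequence of elements of $S$, which we call letters. Inside a product of group elements, a string stands for the product of its letters. We never cancel letters, and $|\alpha|$ denotes the number of letters of $\alpha$. The inverse of a string is a string of the same length.

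To store our tables compactly, we use the following form of Siegel's highly independent hashing \cite{Sie04}.

\begin{lemma}[{\cite[Corollary 1]{CPT15}}]
\label{lem:hash}
Fix $\gamma>0$. For $k,r\leq m^{O(1)}$, there is a $k$-wise independent family of functions from $[m]$ to $[r]$, each of which can be stored in $O(km^{\gamma})$ words and evaluated in constant time.
\end{lemma}

\section{Memory Cells as Expander Walks}
\label{sec:walks}
In this section we prove Theorem~\ref{thm:access}. We first fix the parameters. Let $\lambda$ be as in Lemma~\ref{lem:cayley}, and let $\kappa$ be an integer with $\lambda^{\kappa-1}\leq 5^{-1/2}$. For a positive integer $h$, put
\[
\ell=\kappa h,\qquad \Delta=(\ell+1)(h+1)+\ell,\qquad \eta=8\lambda^h .
\]
Since $\Delta=O(h^2)$ while $\eta$ decays exponentially, we can fix a constant $h$ for which $24\Delta\eta\leq 1/64$. Take $\Gamma$ and $S$ from Lemma~\ref{lem:cayley} with $6n\lambda^{-h}\leq|\Gamma|=O(n)$. Let $\rho=O(\log n)$ be the least integer with $\lambda^\rho<1/|\Gamma|$. Applying \eqref{eq:mixing} to two point masses shows that every element of $\Gamma$ is the product of a string of length $\rho$. Finally, let
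\[
K=\max\left\{128\rho,\ \left\lceil\frac{\ln(5m)}{2\eta}\right\rceil\right\}=O(\log m).
\]

\begin{definition}[\textbf{Sites and moves}]
The elements of $\Gamma$ are called \emph{sites}. A \emph{move} is given by a site $g$ and strings $a,w$ with $|a|\leq h+1$ and $|w|\leq\ell$. It leads from $g$ to $agw$.
\end{definition}

Each node hosts $O(1)$ sites, and we connect two nodes whenever a move joins their sites. Every site is an endpoint of $O(1)$ moves. Hence the degree is bounded, and we can fix a coloring of the moves by $O(1)$ colors in which distinct moves of the same color have no common endpoint.

\begin{definition}[\textbf{Tapes, walks and copies}]
The \emph{tape} of an address $x$ consists of strings $a_t(x)\in S^h$ and $w_t(x)\in S^\ell$ for $1\leq t\leq 2K$. The \emph{walk} of $x$ is given by $\pi_0(x)=1$ and $\pi_t(x)=a_t(x)\pi_{t-1}(x)$. For every $K<t\leq 2K$, the site $\pi_t(x)$ stores a \emph{copy} of $x$, which consists of a value and a timestamp.
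\end{definition}

A site that appears several times on a walk stores one copy. A tape has $O(\log m)$ letters, so it fits in $O(1)$ words.

\subsection{The Traversal}
Let $x_1,\dots,x_R$ be a list of distinct addresses, where $R\leq 3n$. We create a packet for each of them, and a smaller index means a higher priority. The packet of $x$ carries the tape of $x$ and two strings $\alpha$ and $\delta$. The traversal has $2K$ rounds. At the end of round $t$, all packets are on distinct sites, and the packet of $x$ is on the site
\begin{equation}
\label{eq:position}
\alpha\,\pi_t(x)\,\delta .
\end{equation}
The \emph{debt} of the packet is $(\ell+1)|\alpha|+|\delta|$. For the initial placement we fix distinct sites $g_1,\dots,g_{3n}$. Packet $i$ starts on $g_i$, with $\alpha$ empty and with $\delta$ a fixed string of length $\rho$ whose product is $g_i$. Round $t$ proceeds as follows.

\begin{enumerate}[label=\roman*.]
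\item (\textbf{Planning}) Consider the packet of $x$, which is on a site $u$. It chooses a move, and updates its strings so that \eqref{eq:position} describes the target of that move.
\begin{enumerate}[label=\alph*.]
\item If $\alpha$ is empty, the packet removes the last letter $b$ of $\delta$ (if $\delta$ is empty, it stays empty and $b=1$). The planned move leads to $a_t(x)\,u\,b^{-1}$.
\item Otherwise, the packet appends the string $a_t(x)^{-1}$ to $\alpha$, and then removes from $\alpha$ the string $c$ of its first $h+1$ letters. It also appends $w_t(x)$ to $\delta$. The planned move leads to $c^{-1}\,u\,w_t(x)$.
\end{enumerate}

\item (\textbf{Moving}) The colors are processed in a fixed order. A packet attempts its planned move when the color of that move comes up, unless it has already abandoned it. If no other packet is on the target, it moves there. Otherwise, we say that it has an \emph{encounter}. If the occupant has a higher priority, the packet stays and abandons its move. If the occupant has a lower priority, the two exchange their sites, and the occupant is \emph{displaced}. A displaced packet that has not yet attempted its own move abandons it.

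\item (\textbf{Correcting}) Whenever a packet abandons a move with strings $a,w$, it replaces $(\alpha,\delta)$ by $(a^{-1}\alpha,\delta w^{-1})$. Whenever it is displaced by another packet's move with strings $a,w$, it makes the same replacement with these strings. If both happen together, the abandoned move is corrected first. Each such replacement is called a \emph{correction}.
\end{enumerate}

The updates in step (i) describe the stated targets because $\pi_{t-1}(x)=a_t(x)^{-1}\pi_t(x)$. A correction changes the described site from $agw$ to $g$, and so \eqref{eq:position} holds at the end of the round. We record two facts about the debt. Planning lowers a positive debt by exactly one, since in case (b) the string $\alpha$ loses one letter and $\delta$ gains $\ell$, and it leaves a zero debt unchanged. A correction raises the debt by at most $\Delta$.

A packet makes $O(1)$ corrections per round, so its strings have $O(K)$ letters and fit in $O(1)$ words. Therefore, a round takes constant time and the traversal takes time $O(\log m)$.

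\begin{definition}[\textbf{Served packets and conflicts}]
A packet is \emph{at home} in round $t$ if its debt is zero at the end of that round. It is \emph{served} if it is at home in more than $K/2$ of the rounds $K+1,\dots,2K$.

Let $u_i$ be the site of packet $i$ at the start of a round, and let $z_i$ be the target that it plans. Packet $i$ has a \emph{conflict} in this round if $z_i\in\{u_1,\dots,u_R\}\cup\{z_1,\dots,z_{i-1}\}$.
\end{definition}

\begin{lemma}
\label{lem:served}
If a traversal of $R$ packets has at most $6\eta RK$ conflicts in total, then at most $R/32$ of the packets are not served.
\end{lemma}
\begin{proof}
We first show that a round has no more encounters than conflicts. Let $U=\{u_1,\dots,u_R\}$. Every packet whose target is in $U$ has a conflict. Now consider a site $z\notin U$ that is the target of $k\geq 1$ packets, of which exactly $k-1$ have a conflict. A packet attempts a move only from its site in $U$, so displaced packets are always put on sites in $U$. The first attempt to move to $z$ therefore finds it empty, and there are at most $k-1$ encounters at $z$.

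An encounter causes at most two corrections. Hence, the initial debts and all increases of debts sum to at most $R\rho+12\Delta\eta RK$. If a packet is not at home in round $t$, then it repays one unit in round $t+1$, or else $t=2K$ and it ends with at least one unit. Thus, the same quantity bounds the number of pairs of a packet and a round in which it is not at home. A packet that is not served accounts for at least $K/2$ such pairs. The number of these packets is therefore at most
\[
\frac{2}{K}\,(R\rho+12\Delta\eta RK)=R\left(\frac{2\rho}{K}+24\Delta\eta\right)\leq\frac{R}{32}.\qedhere
\]
\end{proof}

\subsection{Choosing the Tapes}

\begin{lemma}
\label{lem:conflicts}
Fix a list of $R\leq 3n$ distinct addresses, and let their tapes be independent and uniformly random. The traversal has more than $6\eta RK$ conflicts with probability at most $e^{-2\eta RK}$.
\end{lemma}
\begin{proof}
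\textbf{A single round:}
Fix $t$, and condition on the parts of the tapes that belong to earlier rounds. This determines the distinct sites $u_i$, the strings of all packets, and the case of step (i) that applies to each packet. Condition also on $w_t(x_i)$ for the packets in case (a), and on $a_t(x_i)$ for the packets in case (b). The targets are now independent, and they have the following form, where the sites $y_i$ are fixed:
\begin{align*}
\text{case (a):}\quad & z_i=a_t(x_i)\,y_i, && y_i=u_ib_i^{-1}, && a_t(x_i)\text{ uniform in }S^h;\\
\text{case (b):}\quad & z_i=y_i\,w_t(x_i), && y_i=c_i^{-1}u_i, && w_t(x_i)\text{ uniform in }S^\ell.
\end{align*}
Let $\nu_i$ be the distribution of $z_i$. We claim that
\begin{equation}
\label{eq:anyset}
\sum_{i=1}^R\nu_i(Z)\leq\eta R\qquad\text{for every }Z\subseteq\Gamma\text{ with }|Z|\leq 2R.
\end{equation}
Let $f_a(y)$ and $f_b(y)$ be the numbers of packets with $y_i=y$ in the two cases. The site $u_i$ is determined by $y_i$ together with $b_i\in S$ or $c_i\in S^{h+1}$. Since the $u_i$ are distinct, we have $f_a\leq 5$ and $f_b\leq 5^{h+1}$ everywhere. Also, $\|f_a\|_1+\|f_b\|_1=R$, and so $\|f_a\|_2^2\leq 5R$ and $\|f_b\|_2^2\leq 5^{h+1}R$. By \eqref{eq:mixing},
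\begin{align*}
\sum_{i}\nu_i(Z)&=\langle f_a,P_{\mathrm{left}}^h\mathbf{1}_Z\rangle+\langle f_b,P_{\mathrm{right}}^\ell\mathbf{1}_Z\rangle\\
&\leq\frac{2R^2}{|\Gamma|}+\sqrt{10}\,\lambda^hR+\sqrt{10}\,5^{h/2}\lambda^\ell R
\leq(1+2\sqrt{10})\lambda^hR\leq\eta R,
\end{align*}
where we used $2R\leq 6n\leq\lambda^h|\Gamma|$ and $5^{h/2}\lambda^{\ell}\leq\lambda^h$. This proves \eqref{eq:anyset}.

Now reveal the remaining strings of round $t$ in the order $i=1,\dots,R$. Given everything that was revealed before it, packet $i$ has a conflict with probability
\[
q_{t,i}=\nu_i\big(\{u_1,\dots,u_R\}\cup\{z_1,\dots,z_{i-1}\}\big).
\]
Inequality \eqref{eq:anyset} holds for all sets $Z$ simultaneously, so we may apply it to $Z=\{u_1,\dots,u_R,z_1,\dots,z_R\}$. We get that $\sum_i q_{t,i}\leq\eta R$ in every outcome.

\medskip\noindent\textbf{All rounds:}
Let $X_{t,i}$ indicate a conflict of packet $i$ in round $t$, and let $X=\sum_{t,i}X_{t,i}$. The conditional expectation of $e^{X_{t,i}}$ is $1+(e-1)q_{t,i}\leq e^{2q_{t,i}}$. Taking conditional expectations from the last revealed string to the first gives
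\[
\mathbb{E}\Big[\exp\Big(X-2\sum_{t,i}q_{t,i}\Big)\Big]\leq 1.
\]
Since $\sum_{t,i}q_{t,i}\leq 2\eta RK$ always holds, we have $\mathbb{E}[e^X]\leq e^{4\eta RK}$. Markov's inequality completes the proof.
\end{proof}

\begin{lemma}
\label{lem:tapes}
There is a choice of tapes, which can be stored in $O(nm^\gamma)$ words and evaluated at any address in time $O(\log m)$, such that:
\begin{enumerate}
\item For every list of at most $3n$ distinct addresses and every $R$, at most $R/32$ of the first $R$ packets are not served.
\item Every site stores $O((m/n)\log m)$ copies.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $r=5^{2K(h+\ell)}=m^{O(1)}$ possible tapes. We draw the tapes from the family of Lemma~\ref{lem:hash} with $k=3n$, reading a hash value in base 5.

\medskip\noindent\textbf{Serving every prefix:}
There are at most $m^R$ lists of length $R$, and $e^{-2\eta K}\leq 1/(5m)$. By Lemmas~\ref{lem:served} and~\ref{lem:conflicts}, except with probability $\sum_{R\geq1}5^{-R}=1/4$, every list of every length $R\leq 3n$ has at most $R/32$ packets that are not served. A packet is blocked or displaced only by packets of higher priority, and it treats a site occupied by a packet of lower priority as empty. Thus, the first $R$ packets of a list behave exactly as in the traversal of that prefix alone, and the first property follows.

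\medskip\noindent\textbf{Balancing the copies:}
Fix a site $g$, and let $N$ be the number of addresses with a copy on $g$. For $t>K\geq\rho$, inequality \eqref{eq:mixing} gives $\Pr[\pi_t(x)=g]\leq 2/|\Gamma|$. Hence, $N$ is a sum of $3n$-wise independent indicators, with $\mathbb{E}[N]\leq\mu:=2Km/|\Gamma|$. For $j=\lceil\log(4|\Gamma|)\rceil\leq 3n$ and $z=\lceil 2\mu\rceil+j$, we have
\[
\Pr[N\geq z]\leq\frac{\mathbb{E}\binom{N}{j}}{\binom{z}{j}}\leq\frac{\mu^j}{z(z-1)\cdots(z-j+1)}\leq 2^{-j}\leq\frac{1}{4|\Gamma|}.
\]
Since $z=O((m/n)\log m)$, the second property fails with probability at most $1/4$. Both properties therefore hold with probability at least $1/2$.
\end{proof}

\subsection{Reading and Writing}

\ThmAccess*

\begin{proof}
Every node stores the tapes of Lemma~\ref{lem:tapes}. The set of copies on a node never changes, so we keep it in a static dictionary with linear space and constant worst-case access time \cite{FKS84}. Initially, every copy holds the value of its cell and the timestamp 0. Between operations we maintain the majority invariant of \cite{UW87}: among the copies of $x$, those with the latest timestamp hold the current value of $x$, and they include the copy on $\pi_t(x)$ for more than $K/2$ of the indices $K<t\leq 2K$.

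\medskip\noindent\textbf{Prioritized reading:}
We route the addresses to their initial sites, compute their tapes, and run the traversal. A packet that is at home in a round $t>K$ inspects the copy on its site, and remembers the value with the latest timestamp that it has seen. Two sets of more than $K/2$ of these indices intersect, so every served packet holds the current value of its cell. The packets are then routed back, each knowing whether it was served. By Lemmas~\ref{lem:routing} and~\ref{lem:tapes}, this proves (a).

\medskip\noindent\textbf{Complete access:}
We keep a pool of requests and work in phases. In a phase, every node that still has waiting requests adds one of them to the pool. We then run the traversal on the pool, in an arbitrary order, and remove the served requests. At most a $1/32$ fraction remains, so the pool never has more than $2n$ requests. After $O(\log n)$ phases no request is waiting, and after $O(\log n)$ more the pool is empty. The total time is $O(\log n\log m)$.

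Reads are handled as above. In the $j$-th write operation, a packet that is at home in a round $t>K$ stores its value with the timestamp $j$. Every request is eventually served, so the invariant holds when the operation ends.

\medskip\noindent\textbf{Bounding the timestamps:}
After the $j$-th write operation, we read the single address that is congruent to $j$ modulo $m$. This succeeds by (a) with $R=1$. We broadcast its value, and all of its copies take this value and the timestamp $j$. This costs $O(\log m)$ time, and it ensures that all timestamps lie between $j-m$ and $j$. It therefore suffices to store them modulo $m+1$.
\end{proof}

\section{\erew{} Programs as Network Algorithms}
\label{sec:main}
We now use the prioritized access to prove our main result.

\ThmMain*

\begin{proof}
We divide the execution into \emph{epochs} of $L$ steps, padding the last one with idle steps. It suffices to simulate one epoch in time $O(\log n\log m)$. The cells are maintained by Theorem~\ref{thm:access}, and they are written only at the end of the epoch. Let $M[x]$ be the value of cell $x$ at its start.

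An \emph{event} is a pair $e=(\tau,i)$ of a step $1\leq\tau\leq L$ and a processor $i$, and we write $\tau(e)=\tau$. In the actual execution, let $s^*(e)$ be the state of $i$ before step $\tau$, let $x^*(e)=\addr(s^*(e))$, and let $v^*(e)$ be the value that $i$ reads. By exclusive access, distinct events of the same step have distinct addresses $x^*(e)$.

\medskip\noindent\textbf{Construction of the algorithm:}
The algorithm has a \emph{frontier} $F$, and an event is \emph{active} if $\tau(e)\leq F$. For every active event it keeps guesses $s(e)$ and $v(e)$, and we write $x(e)=\addr(s(e))$. It also keeps a \emph{cache} $C$, initially empty, of addresses $x$ for which it has read $M[x]$. A \emph{sweep} consists of three steps, each of which is applied to all active events simultaneously.

\begin{enumerate}[label=\roman*.]
\item (\textbf{States}) If $e=(1,i)$, set $s(e)$ to the state of $i$ at the start of the epoch. If $e=(\tau,i)$ with $\tau>1$, set $s(e):=\nxt(s(e'),v(e'))$, where $e'=(\tau-1,i)$.

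\item (\textbf{Fetching}) Let $X$ be the set of addresses $x(e)$ of active events that are not in $C$. For $x\in X$, let $\tau_x$ be the earliest step of an active event with $x(e)=x$. List $X$ in nondecreasing order of $\tau_x$, apply Theorem~\ref{thm:access}(a), and add the addresses that were read to $C$.

\item (\textbf{Values}) If there is an event $e'$ with $x(e')=x(e)$ and $\tau(e')<\tau(e)$, take the lexicographically last one and set $v(e):=\out(s(e'),v(e'))$. Otherwise, set $v(e):=M[x(e)]$ if $x(e)\in C$, and $v(e):=0$ if not.
\end{enumerate}

The right-hand sides refer to the guesses at the beginning of the respective step. An event that has just become active receives its first guesses in the next sweep. No rule uses them earlier, since no active event has a later step. The epoch proceeds as follows.

\begin{enumerate}
\item For $F=1,\dots,L$, activate the events of step $F$ and perform four sweeps.
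\item Perform $L$ additional sweeps.
\item For every address that some event accesses, let $e$ be the last such event, and write $\out(s(e),v(e))$ to it by Theorem~\ref{thm:access}(b). Processor $i$ takes the state $\nxt(s(e),v(e))$ for $e=(L,i)$.
\end{enumerate}

\noindent\textbf{A sweep halves the weight of the errors:}
An active event is \emph{good} if $s(e)=s^*(e)$, $v(e)=v^*(e)$ and $x(e)\in C$. Otherwise, and in particular if it has no guesses yet, it is \emph{bad}. We give $e$ the weight $\omega(e)=8^{F-\tau(e)}\geq 1$, and the weight of a set is the sum over its elements. Let $B$ and $B'$ be the sets of bad events before and after a sweep. We show that
\begin{equation}
\label{eq:halving}
\text{if }\omega(B)\leq 2n,\quad\text{then }|X|\leq 3n\ \text{ and }\ \omega(B')\leq\omega(B)/2.
\end{equation}

Let $B^+$ be the set of active events $(\tau+1,i)$ with $(\tau,i)\in B$, and let $A=B\cup B^+$. Then $\omega(B^+)\leq\omega(B)/8$ and $\omega(A)\leq 9\omega(B)/8$. From here on, $s(e)$ and $x(e)$ refer to the guesses after step (i). Every event outside $B^+$ has the correct state, because its step is 1 or its predecessor was good. Every event outside $A$ is thus unchanged, and it is still good when step (iii) begins.

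It follows that only events of $A$ have their addresses in $X$. Hence $|X|\leq|A|\leq\omega(A)\leq 3n$, and step (ii) is well defined. Give $x\in X$ the weight $8^{F-\tau_x}$. These are weights of distinct events of $A$, and along the list they form a sequence $\omega_1\geq\dots\geq\omega_{|X|}$. Put $\omega_{|X|+1}=0$, and let $N_R\leq R/32$ be the number of unread addresses among the first $R$. The total weight of the unread addresses is
\begin{equation}
\label{eq:unread}
\sum_{R}(\omega_R-\omega_{R+1})N_R\leq\frac{1}{32}\sum_R(\omega_R-\omega_{R+1})R=\frac{1}{32}\sum_R\omega_R\leq\frac{\omega(A)}{32}.
\end{equation}

Consider an event $e\in B'\setminus B^+$. Its state is correct, so we may write $x=x(e)=x^*(e)$. There are two reasons for which it can be bad.

In the first case, $x\notin C$ after step (ii). Then $x$ is an unread address of $X$, and $\tau(e)\geq\tau_x$. By exclusive access, each step has at most one event whose true address is $x$. The events of this case that belong to $x$ therefore weigh at most $(1+\frac18+\frac1{64}+\cdots)\,8^{F-\tau_x}$. By \eqref{eq:unread}, all events of this case weigh at most $\frac87\cdot\frac{\omega(A)}{32}=\frac{\omega(A)}{28}$.

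In the second case, $x\in C$ and $v(e)\neq v^*(e)$. Let $\tau_0$ be the last step before $\tau(e)$ in which the actual execution of the epoch accesses $x$, with $\tau_0=0$ if there is none. We claim that there is an event $e'\in A$ with
\[
\tau_0\leq\tau(e')<\tau(e)\qquad\text{and}\qquad x\in\{x(e'),x^*(e')\}.
\]
Suppose not. Then all events in this range of steps that have $x$ as their guessed or true address are good when step (iii) begins. If $\tau_0>0$, the only such event is the true access of step $\tau_0$, and step (iii) gives $e$ the value that this access writes. If $\tau_0=0$, there is no such event, and step (iii) gives $e$ the value $M[x]$. Either way $v(e)=v^*(e)$, a contradiction.

We charge $e$ to such an $e'$. By the choice of $\tau_0$ and by exclusive access, $e$ is the unique first event after step $\tau(e')$ whose true address is $x$. Thus, $e'$ is charged at most once for $x(e')$ and at most once for $x^*(e')$, and each time by an event of weight at most $\omega(e')/8$. The events of the second case therefore weigh at most $\omega(A)/4$. Altogether,
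\[
\omega(B')\leq\frac{\omega(B)}{8}+\left(\frac1{28}+\frac14\right)\cdot\frac{9\,\omega(B)}{8}=\frac{25}{56}\,\omega(B),
\]
which proves \eqref{eq:halving}.

\medskip\noindent\textbf{Correctness:}
We claim that whenever the frontier is about to advance, the bad events weigh at most $n/8$. This holds initially, when no event is active. Advancing multiplies all weights by 8 and adds $n$ bad events of weight 1, for a total of at most $2n$. By \eqref{eq:halving}, four sweeps bring this back to at most $n/8$. In particular, the hypothesis of \eqref{eq:halving} holds in every sweep. After the $L$ additional sweeps, the bad events weigh at most $2^{-L}n/8<1$, so there are none. All guesses are then correct, and the last stage of the epoch produces the true configuration of the \pram{}.

\medskip\noindent\textbf{Complexity:}
Node $i$ stores the guesses of the $L$ events of processor $i$. In addition, we keep the sorted list of Lemma~\ref{lem:list}, which is emptied at the start of the epoch. For every event $e=(\tau,i)$ that has a guessed state, the list has a record with key $(x(e),\tau,i)$ that contains its guesses. For every $x\in C$, it has a record with key $(x,0,0)$ that contains $M[x]$.

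Each node performs step (i) locally in time $O(L)$. Only the states of events in $A$ can change. There are at most $3n$ such events, and at most $L$ on each node, so their records are updated by one batch of deletions and one batch of insertions.

In step (ii), an address belongs to $X$ exactly if its first record in the list has a positive step, and this step is $\tau_x$. A prefix computation identifies these records. We spread the addresses, sort them by $\tau_x$, and apply Theorem~\ref{thm:access}(a), in total time $O(\log m)$. The new cache records form one more batch of insertions.

In step (iii), the records with the same address and step form a block of the list. An event needs only the record that immediately precedes its block. If that record has the same address, it is either the required event $e'$ or, when there is no such event, the cache record. Otherwise, the new value is 0. One prefix computation gives every record its predecessor, and a second passes the predecessor of each block to the whole block. The values are updated in place, and those that have changed are sent to the nodes of their processors. An event that is good both before and after the sweep keeps its value, so there are at most $|B|+|B'|\leq 3n$ messages. Each node sends and receives $O(\log n)$ of them, and Lemma~\ref{lem:routing} applies.

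An epoch has $5L$ sweeps. Their $15L$ batches take time $O(\log^2 n)$ in total, and the rest of each sweep takes time $O(\log m)$. The final writes are given by the last record of each address, if its step is positive. They go to distinct addresses, and each node holds $O(\log n)$ of them, so they take time $O(\log n\log m)$. Hence, an epoch takes time $O(\log n\log m)$, and the $\lceil T/L\rceil$ epochs take time $O((T+\log n)\log m)$. Beyond the memory of Theorem~\ref{thm:access}, each node uses $O(\log n)$ words.
\end{proof}

\section{Application: Concurrent Access with Parallel Slackness}
\label{sec:crcw}

\ThmSlack*

\begin{proof}
Each node hosts $L$ processors. We handle the read phase and then the write phase. In each of them, we insert the requests into an empty sorted list in $L$ batches, with the address and the index of the processor as the key. By Lemma~\ref{lem:list}, this takes time $O(\log^2 n)$. A prefix computation marks the first request for each address. The marked requests have distinct addresses, and each node holds $O(\log n)$ of them, so Theorem~\ref{thm:access}(b) executes them in time $O(\log n\log m)$.

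In the write phase, the marked requests are exactly those that should succeed. In the read phase, another prefix computation copies each value to all requests for its address. We return the answers by $L$ applications of Lemma~\ref{lem:routing}, where the $j$-th application serves the $j$-th processor of every node. This takes time $O(\log^2 n)$.
\end{proof}

\section{Handling Unbalanced Loads}
\label{sec:routing}
It remains to prove the two lemmas on routing and lists from Section~\ref{sec:prelim}.

\LemRouting*

\begin{proof}
We use a $d$-regular bipartite graph between two copies of the set of nodes, in which every left set $Y$ with $|Y|\leq\beta n$ has at least $0.9d|Y|$ neighbors. Random regular bipartite graphs have this property for suitable constants $d\geq 20$ and $\beta>0$ (see, e.g., \cite{HLW06}). Such a set $Y$ has at least $0.8d|Y|$ \emph{unique} neighbors, which are adjacent to exactly one of its members. Since $0.8d>d/2+3$, at least half of its members have four unique neighbors.

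In a \emph{peeling round}, every member of $Y$ that has at least four unique neighbors adopts four of them as its children and leaves $Y$. This takes constant time, and at most half of $Y$ remains. An adopted vertex is adjacent to no remaining member, so no vertex is adopted twice during the peeling of a set.

We first show how to spread $cn$ tokens, where $c$ is a constant and each node holds at most $\Lambda=\Theta(\log n)$ of them.

\medskip\noindent\textbf{Spreading most of the tokens:}
Tokens are either active or parked, and initially all are active. Put $\Lambda_j=0.8^j\Lambda$. At the start of stage $j\geq 0$, each node has at most $\Lambda_j$ active tokens, and we stop once $\Lambda_j<\max\{20,2c/\beta\}$. In stage $j$, the nodes with more than $\Lambda_j/2$ active tokens form a set of size at most $\beta n$, on which we run $r$ peeling rounds, for a value $r=O(\log\Lambda)$ that is fixed below. A member that has obtained children divides its active tokens evenly among them, and any other member parks its active tokens. Every node then has at most $\Lambda_j/2+\lceil\Lambda_j/4\rceil\leq\Lambda_{j+1}$ active tokens.

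There are $J=O(\log\Lambda)$ stages, which take time $O(\Lambda+rJ)=O(\log n)$. At the end, each node has $O(1)$ active tokens and at most $\sum_j\Lambda_j\leq 5\Lambda$ parked tokens. The set $Y_0$ of nodes with parked tokens has size at most $J2^{-r}\beta n$.

\medskip\noindent\textbf{Spreading the parked tokens:}
Let $J'=\lceil\log_4(5\Lambda)\rceil$, and let $Y_{j+1}$ be the set of all neighbors of $Y_j$. We fix $r$ so that $d^{J'}J2^{-r}\leq 1$, which ensures that $|Y_j|\leq\beta n$ for all $j\leq J'$. We compute these sets in time $O(J')$ and peel each of them completely, in $L+1$ rounds. In a peeling round, a node evaluates fixed Boolean functions of $O(1)$ bits. The peelings of all sets can therefore run simultaneously by bitwise operations on words, in total time $O(\log n)$.

Now, for $j=0,\dots,J'-1$, every node of $Y_j$ divides the parked tokens that it holds evenly among its children from the peeling of $Y_j$. Before step $j$, all parked tokens are on nodes of $Y_j$, with at most $4^{J'-j}$ on each. These steps take time $O(\Lambda)$ and leave at most one parked token per node.

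\medskip\noindent\textbf{Delivering the messages:}
We spread the messages and sort them by destination, together with one query item from every node. By prefix computations, each message learns its rank among those with the same destination, and each node $v$ learns the number $k_v$ of messages addressed to it. Node $v$ creates tokens $(v,1),\dots,(v,k_v)$, and we spread these tokens while recording their moves. Sorting the tokens together with the messages lets the token $(v,j)$ pick up the $j$-th message for $v$. Finally, we undo the sorting and replay the recorded moves in reverse, which brings every token back to its node.
\end{proof}

\LemList*

\begin{proof}
Let $I=\Theta(n\log n)$ bound the total number of insertions, and let $Q=\lceil I/(n-1)\rceil$. We partition the keys into intervals, starting with a single interval. Each interval is assigned to a node of its own, which stores its records in a sorted array, called a \emph{bucket}, of size at most $2Q$.

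To process a batch, we spread the updates and sort them together with the left endpoints of the intervals. Each update learns its bucket and its rank among the updates of that bucket, and each bucket learns its new size. A bucket whose new size is at most $2Q$ has at most $2Q$ updates. These are delivered by Lemma~\ref{lem:routing} and merged locally, in time $O(\log n)$.

A bucket whose new size is $z>2Q$ is cut into $k=\lfloor z/Q\rfloor\geq 2$ buckets with sizes between $Q$ and $2Q$. Let $Z$ be the sum of these sizes $z$ in the batch. Since each $z$ is $O(n)$, a prefix sum divides these buckets into $O(1+Z/n)$ groups with $O(n)$ old and new records each. For one group at a time, we spread and sort the records, cut each bucket, and route its pieces to its old node and to the next $k-1$ unused nodes. This takes time $O((1+Z/n)\log n)$.

Consider the sum of $\max\{0,\text{size}-Q\}$ over all buckets. An insertion raises it by at most one, a deletion does not raise it, and a cut lowers it by $(k-1)Q$. Hence, $\sum(k-1)\leq I/Q\leq n-1$ over all cuts, so we never run out of nodes. Moreover, $z<(k+1)Q\leq 3(k-1)Q$, so the values $Z$ of all batches sum to at most $3I$. The total time is therefore $O(\log^2 n)$.

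For a prefix computation, each node first combines the records of its bucket. We sort the results by interval, compute their prefixes and return them, and each node finishes with a pass over its bucket. This takes time $O(Q+\log n)=O(\log n)$.
\end{proof}

\begin{thebibliography}{DELLM22}

\bibitem[AHMP87]{AHMP87}
H.~Alt, T.~Hagerup, K.~Mehlhorn, and F.~P. Preparata.
Deterministic simulation of idealized parallel computers on more realistic ones.
\emph{SIAM J. Comput.}, 16(5):808--835, 1987.

\bibitem[AKS83]{AKS83}
M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi.
An $O(n\log n)$ sorting network.
In \emph{STOC}, pages 1--9, 1983.

\bibitem[AKS87]{AKS87}
M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi.
Deterministic simulation in LOGSPACE.
In \emph{STOC}, 1987.

\bibitem[CPT15]{CPT15}
T.~Christiani, R.~Pagh, and M.~Thorup.
From independence to expansion and back again.
In \emph{STOC}, 2015. Full version: arXiv:1506.03676.

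\bibitem[DELLM22]{DELLM22}
I.~Dinur, S.~Evra, R.~Livne, A.~Lubotzky, and S.~Mozes.
Locally testable codes with constant rate, distance, and locality.
In \emph{STOC}, 2022.

\bibitem[FKS84]{FKS84}
M.~L. Fredman, J.~Koml\'os, and E.~Szemer\'edi.
Storing a sparse table with $O(1)$ worst case access time.
\emph{J. ACM}, 31(3), 1984.

\bibitem[HB94]{HB94}
K.~T. Herley and G.~Bilardi.
Deterministic simulations of PRAMs on bounded degree networks.
\emph{SIAM J. Comput.}, 23(2):276--292, 1994.

\bibitem[Her89]{Her89}
K.~T. Herley.
Efficient simulations of small shared memories on bounded degree networks.
In \emph{FOCS}, pages 390--395, 1989.

\bibitem[HLW06]{HLW06}
S.~Hoory, N.~Linial, and A.~Wigderson.
Expander graphs and their applications.
\emph{Bull. Amer. Math. Soc.}, 43(4), 2006.

\bibitem[HPP01]{HPP01}
K.~T. Herley, A.~Pietracaprina, and G.~Pucci.
Implementing shared memory on mesh-connected computers and on the fat-tree.
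\emph{Inform. and Comput.}, 165(2), 2001.

\bibitem[Jef85]{Jef85}
D.~R. Jefferson.
Virtual time.
\emph{ACM Trans. Program. Lang. Syst.}, 7(3), 1985.

\bibitem[KU88]{KU88}
A.~R. Karlin and E.~Upfal.
Parallel hashing: An efficient implementation of shared memory.
\emph{J. ACM}, 35(4), 1988.

\bibitem[Lei85]{Lei85}
F.~T. Leighton.
Tight bounds on the complexity of parallel sorting.
\emph{IEEE Trans. Comput.}, 34(4), 1985.

\bibitem[LPP90]{LPP90}
F.~Luccio, A.~Pietracaprina, and G.~Pucci.
A new scheme for the deterministic simulation of PRAMs in VLSI.
\emph{Algorithmica}, 5, 1990.

\bibitem[Lub94]{Lub94}
A.~Lubotzky.
\emph{Discrete Groups, Expanding Graphs and Invariant Measures}.
Birkh\"auser, 1994.

\bibitem[MSW97]{MSW97}
F.~Meyer auf der Heide, M.~Storch, and R.~Wanka.
Optimal tradeoffs between size and slowdown for universal parallel networks.
\emph{Theory Comput. Syst.}, 30:627--644, 1997.

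\bibitem[MV84]{MV84}
K.~Mehlhorn and U.~Vishkin.
Randomized and deterministic simulations of PRAMs by parallel machines with restricted granularity of parallel memories.
\emph{Acta Inform.}, 21, 1984.

\bibitem[PU87]{PU87}
D.~Peleg and E.~Upfal.
The generalized packet routing problem.
\emph{Theoret. Comput. Sci.}, 53, 1987.

\bibitem[PU89]{PU89}
D.~Peleg and E.~Upfal.
The token distribution problem.
\emph{SIAM J. Comput.}, 18(2), 1989.

\bibitem[Ran91]{Ran91}
A.~G. Ranade.
How to emulate shared memory.
\emph{J. Comput. System Sci.}, 42(3), 1991.

\bibitem[Sch96]{Sch96}
L.~J. Schulman.
Coding for interactive communication.
\emph{IEEE Trans. Inform. Theory}, 42(6), 1996.

\bibitem[Sie04]{Sie04}
A.~Siegel.
On universal classes of extremely random constant-time hash functions.
\emph{SIAM J. Comput.}, 33(3), 2004.

\bibitem[UW87]{UW87}
E.~Upfal and A.~Wigderson.
How to share memory in a distributed system.
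\emph{J. ACM}, 34(1), 1987.

\bibitem[Val90]{Val90}
L.~G. Valiant.
A bridging model for parallel computation.
\emph{Commun. ACM}, 33(8), 1990.

\bibitem[VB81]{VB81}
L.~G. Valiant and G.~J. Brebner.
Universal schemes for parallel communication.
In \emph{STOC}, pages 263--277, 1981.

\end{thebibliography}

\end{document}
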